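\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{pr}{Proposition}
\newtheorem{co}{Corollary}

\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\calF{{\cal F}}
\def\calM{{\cal M}}
\def\a{\alpha}
\def\b{\beta}
\def\e{\varepsilon}
\def\la{\lambda}
\def\cf{\mathop{\rm cf}}
\def\sign{\mathop{\rm sign}}
\def\pf{\noindent{\bf Proof: \ }}
\newcommand{\qed}{\hfill\vrule height6pt width6pt depth0pt\medskip}

\title{Injective Banach spaces that are isomorphic to dual spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Haydon \cite{hay} showed that an injective Banach space which is a second dual is isomorphic to $\ell_\infty(\Gamma)$ for some set $\Gamma$. We prove that an injective Banach space which is a dual is isomorphic to $L_\infty(\mu)$ for some measure $\mu$. For dual spaces, this settles the problem of whether every injective space is isomorphic to a $1$-injective space.
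\end{abstract}

\section{Introduction}

A Banach space is injective if it is complemented in every Banach space that contains it, and $1$-injective if the projection can always be taken of norm one. The $1$-injective spaces are the spaces $C(K)$ with $K$ extremally disconnected, and they include the duals $L_\infty(\mu)$ of $L_1$ spaces. It is an old problem whether every injective space is isomorphic to a $1$-injective one; see \cite{zip}. Here we solve this problem for dual spaces. Theorem \ref{main} says that
\begin{quote}
{\sl every injective Banach space that is isomorphic to a dual space is isomorphic to $L_\infty(\mu)$ for some measure $\mu$.}
\end{quote}
Since $X^*$ is injective exactly when $X$ is an ${\cal L}_1$ space \cite{lr}, it follows that the dual of an ${\cal L}_1$ space, and in particular the dual of a complemented subspace of an $L_1$ space, is isomorphic to the dual of an $L_1$ space. Theorem \ref{lattice} identifies that $L_1$ space: it is the lattice generated by a suitable copy of $X$. No set theoretic hypothesis is needed.

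Two cases of Theorem \ref{main} are classical. If $X$ is separable and infinite dimensional, then an injective $X^*$ is isomorphic to $\ell_\infty$ by Lindenstrauss' theorem \cite{lin2}. If $X$ is itself a dual, then $X^*$ is isomorphic to some $\ell_\infty(\Gamma)$ by Haydon's theorem \cite{hay}. In both cases $X$ has a copy of $\ell_1(\Gamma)$ as large as its density character permits. This fails in general, already for $X=L_1\{-1,1\}^{\aleph_1}$. The closest work we know on general duals is Rosenthal's \cite{ros1}. He classified the spaces $L_\infty(\mu)$ with $\mu$ finite, and he proved that an injective dual space which does not contain $\ell_\infty(\aleph_1)$ {\sl embeds} into one of them. Corollary \ref{ccc} shows that such a space is isomorphic to one of them. To our knowledge even this case of Theorem \ref{main} is new.

The method comes from the proof by Johnson and Schechtman \cite{js} that a subspace of an $L_p$ space, $1<p<2$, which does not contain $\ell_p(\aleph_1)$ embeds into $L_p$ of a finite measure. They write the ambient space as a sum of spaces $L_p\{-1,1\}^\kappa$ and enlarge a conditional expectation onto few coordinates until it is compatible with the subspace, by a closing off argument that goes back to \cite{lin1}. In its kernel they find a new martingale difference with a large piece. Repeating this gives a long family of martingale differences whose large pieces are disjoint. We apply this idea to an operator $U$ on an $L_1$ space, and so obtain two long martingale difference sequences, one in the domain and one in the range, that are correlated through $U$. We then regard $U$ as a noisy channel from the first sequence to the second, and remove the noise by random coding in the manner of Shannon \cite{sha}. The outcome is Theorem \ref{code}, the main result of Section 2: an operator between $L_1$ spaces of finite measures whose range is essentially of density character at least $\la$, where $\cf\la>\aleph_0$, can be followed by a second operator so as to map {\sl onto} $L_1\{-1,1\}^\la$.

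In Section 3 we pass to arbitrary measures and cardinals, and to subspaces that are only locally complemented. There we use the disjoint pieces part of the argument in \cite{js}, together with a variant of Rosenthal's disjointness lemma \cite{ros2}.

We do not solve the problem for injective spaces that are not isomorphic to dual spaces. Such spaces exist, even among the $1$-injective ones \cite{ros1}.

\section{Finite measures}

Scalars are real and operators are bounded and linear. We write $D_\Gamma$ for $\{-1,1\}^\Gamma$ with the uniform product probability on the product $\sigma$-algebra, and $\E_C$ for the conditional expectation onto the functions that depend only on the coordinates in $C\subset\Gamma$. Every measurable function on $D_\Gamma$ depends on countably many coordinates. The symbol $1_A$ also denotes multiplication by $1_A$.

By Maharam's theorem \cite{mah}, \cite{lac}, every $L_1$ space is lattice isometric to an $\ell_1$ sum of spaces $L_1(D_\kappa)$, where each $\kappa$ is zero or infinite. An operator $U$ between $L_1$ spaces has a modulus $|U|$, which is a positive operator with $|Uf|\le |U||f|$ and $\|\,|U|\,\|=\|U\|$; see \cite[Chapter IV]{sch}. Say that an operator $U$ is {\sl $c$-onto}, $c>0$, if $\|U^*f\|\ge c\|f\|$ for all $f$. Such an operator is surjective.

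First we record the form of Pe\l czy\'nski's decomposition method \cite{pel} that we need.

\begin{pr}\label{decomp}
Let $Y=Y_0\oplus\dots\oplus Y_N$, where each $Y_k$ is injective and isomorphic to $\ell_\infty(Y_k)$. If $Z$ is injective, $Z$ embeds into $Y$, and each $Y_k$ embeds into $Z$, then $Z$ is isomorphic to $Y$.
\end{pr}

\pf Each $Y_k$ is isomorphic to its square and to a complemented subspace of $Z$, so $Z\approx Z\oplus Y_k$. Hence $Z\approx Z\oplus Y$. Also $Y\approx Z\oplus W$ for some $W$, so $Y\approx\ell_\infty(Y)\approx\ell_\infty(Z)\oplus\ell_\infty(W)\approx Z\oplus Y$. \qed

For an operator $U$ and an uncountable cardinal $\la$, put
$$
\|U\|_\la:=\inf\{\|U-R\| : \text{the range of $R$ has density character less than }\la\}.
$$
This is a seminorm, $\|U\|_\la\le\|U\|$, and $\|VUW\|_\la\le\|V\|\,\|U\|_\la\|W\|$.

\begin{lm}\label{ess}
Let $\la$ be an uncountable cardinal.
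\begin{itemize}
\item[(a)] If $U$ is the identity on a subspace of density character at least $\la$, then $\|U\|_\la\ge1$. If $U$ is $c$-onto a space of density character at least $\la$, then $\|U\|_\la\ge c$.
\item[(b)] If the domain of $U$ is an $\ell_1$ sum of f\mbox{}ewer than $\cf\la$ spaces $E_j$, then $\|U\|_\la=\sup_j\|U_{|E_j}\|_\la$.
\item[(c)] Let $\cf\la>\aleph_0$, let $U$ be defined on $L_1(\mu)$ with $\mu$ $\sigma$-finite, and let $\|U\|_\la>a$. Then there is a set $G$ with $0<\mu(G)<\infty$ such that $\|U1_{G'}\|_\la>a$ for every $G'\subset G$ of positive measure.
\end{itemize}
\end{lm}

\pf In the first case of (a), an operator $R$ with $\|U-R\|<1$ is an isomorphism on the subspace. In the second, an operator $R$ with $\|U-R\|<c$ is surjective. For (b), approximate $U$ on each $E_j$ separately, and note that a sum of fewer than $\cf\la$ cardinals less than $\la$ is less than $\la$. If (c) fails, then a maximal disjoint family of sets $G'$ of positive measure with $\|U1_{G'}\|_\la\le a$ is countable and exhausts the space, which contradicts (b). \qed

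The next theorem is the heart of the paper.

\begin{thm}\label{code}
Let $\la$ be a cardinal of uncountable cofinality, let $\mu$ and $\nu$ be $\sigma$-finite measures, and let $U:L_1(\mu)\to L_1(\nu)$ satisfy $\|U\|_\la>a>0$. Then there is an operator $\Phi:L_1(\nu)\to L_1(D_\la)$ with $\|\Phi\|\le1$ such that $\Phi U$ is $a/5$-onto.
\end{thm}

\pf By Maharam's theorem, both spaces are isometric to norm one complemented subspaces of $L_1(D)$, where $D=D_\Gamma$ for a large set $\Gamma$. So we may assume that $U$ acts on $L_1(D)$. Let $m$ be the measure on $D$. Multiplying $U$ and $a$ by a constant, we may also assume that $\int|U|1\,dm=1$.

\medskip\noindent{\sl The channel.} We represent $U$ by a measure on $D\times D$, as is usual for operators on $L_1$ (compare \cite{kal}). The formula $\pi(A\times B)=\int_B|U|1_A\,dm$ defines a finitely additive probability on the clopen subsets of $D\times D$. By compactness it extends to a probability $\pi$ on the product $\sigma$-algebra. The marginals of $\pi$ have densities $|U|^*1\in L_\infty(m)$ and $|U|1\in L_1(m)$. In the same way $U$ defines a signed measure dominated by $\pi$. So there is a measurable function $\varphi$ with $|\varphi|\le1$ such that, for all bounded measurable $f$ and $h$,
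\begin{equation}\label{rep}
\int(|U|f)h\,dm=\int f(s)h(t)\,d\pi,\qquad \int(Uf)h\,dm=\int\varphi\, f(s)h(t)\,d\pi .
\end{equation}
Here and below $(s,t)$ is the variable in $D\times D$.

Call $C\subset\Gamma$ {\sl closed} if $|U|W$ and $|U|^*W$ depend only on $C$ whenever $W$ is a Walsh function that depends only on $C$. Increasing unions of closed sets are closed, and every set $C$ lies in a closed set of cardinality at most $|C|+\aleph_0$. Let $\calM_C$ be the $\sigma$-algebra on $D\times D$ generated by $s_{|C}$ and $t_{|C}$. If $C$ is closed, $f$ is bounded, and $\E_Cf=0$, then
\begin{equation}\label{md}
\E_\pi[f(s)\mid\calM_C]=0=\E_\pi[f(t)\mid\calM_C].
\end{equation}
Indeed, let $W$ and $W'$ be Walsh functions that depend only on $C$. By (\ref{rep}), the integrals of $f(s)$ and of $f(t)$ against $W(s)W'(t)$ are $\int fW\,|U|^*W'\,dm$ and $\int fW'\,|U|W\,dm$. Both vanish.

\medskip\noindent{\sl The limiting correlation.} Let $C\subset\Gamma$ with $|C|<\la$. The operator $(I-\E_C)U(I-\E_C)$ differs from $U$ by an operator whose range has density character less than $\la$, so its norm exceeds $a$. Since $\|I-\E_C\|\le2$, there are bounded functions $y_C$ and $z_C$ with
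$$
\|y_C\|_1\le1,\quad\|z_C\|_\infty\le1,\quad \E_Cy_C=\E_Cz_C=0,\quad\int(Uy_C)z_C\,dm>a/4 .
$$
Because $\cf\la>\aleph_0$, any countably many such sets $C$ lie in a single one. Hence there is a number $K$ for which the sets $C$ with $\|y_C\|_\infty\le K$ form a cofinal family ${\cal D}$. Let $(\rho,w)$ be a weak cluster point in $L_2(\pi)\oplus L_2(m)$ of the net $\big(y_C(s)z_C(t),\,|y_C|\big)_{C\in{\cal D}}$. Then
$$
|\rho|\le w(s)\le K\ \ \pi\text{-a.e.},\qquad 0\le w\le K,\qquad\int w\,dm\le1,\qquad\int\varphi\rho\,d\pi\ge a/4 .
$$
For $r>0$ put $b(r):=\int\varphi\,(1_{\{\rho>r\}}-1_{\{\rho<-r\}})\,d\pi$. We have $\int_0^\infty b(r)\,dr\ge a/4$ and $\int_0^\infty m(w>r)\,dr\le1$. So we can fix $r>0$ such that, with $G:=\{w>r\}$,
\begin{equation}\label{r}
b(r)>\frac a5\,m(G)\qquad\text{and}\qquad\pi(|\rho|=r)=0 .
\end{equation}
Notice that $s\in G$ a.e.\ on $\{|\rho|>r\}$. As $b(r)>0$, this gives $m(G)>0$ and $r<K$. Define the odd function $q$ by $q(x)=\sign x$ if $|x|>r/K$ and $q(x)=0$ otherwise.

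Let $N_0=1$. For $n\ge1$ choose an integer $N_n$ so large that
\begin{equation}\label{N}
\frac{K^2}{r^2N_n}\le4^{-n},\qquad\text{and}\qquad \|Z-\rho/K\|_2\le4N_n^{-1/2}\ \Longrightarrow\ \Prob\big(q(Z)\ne q(\rho/K)\big)\le4^{-n}
\end{equation}
for every random variable $Z$ on an extension of $(D\times D,\pi)$. This is possible by Chebyshev's inequality and the second part of (\ref{r}). For $\a<\la$, cut the interval of ordinals $[\omega\a,\omega\a+\omega)$ into consecutive blocks $B_{\a,0},B_{\a,1},\dots$ with $|B_{\a,n}|=N_n$. These blocks partition $\la$.

\medskip\noindent{\sl Two martingale difference sequences.} By recursion on $j<\la$ we choose increasing closed sets $C_j$ with $|C_j|\le|j|+\aleph_0$, and functions $y_j$ and $z_j$. Choose $C_0$ so that $\varphi$ and $\rho$ are $\calM_{C_0}$-measurable and $w$ depends only on $C_0$. Take unions at limit ordinals. Suppose $C_j$ is given and $j\in B_{\a,n}$. By the choice of $\rho$, there is $C\in{\cal D}$ containing $C_j$ such that, with $y_j:=y_C$, $z_j:=z_C$ and $\delta_j:=y_j(s)z_j(t)-\rho$,
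\begin{equation}\label{orth}
\int\delta_i\delta_j\,d\pi\le K^2/N_n\qquad\text{for all $i\in B_{\a,n}$ with $i<j$.}
\end{equation}
Let $C_{j+1}\supset C_j$ be a closed set of cardinality at most $|C_j|+\aleph_0$ on which $y_j$ and $z_j$ depend. Note that $\E_{C_j}y_j=\E_{C_j}z_j=0$.

Next we turn these functions into signs. Let $u_j,v_j$, $j<\la$, be independent variables, uniform on $[-1,1]$ and independent of $(s,t)$. Write $\Prob$ for the resulting probability, under which $(s,t)$ has law $\pi$. Put
$$
\xi_j:=\sign\big(y_j(s)/K-u_j\big),\qquad\eta_j:=\sign\big(z_j(t)-v_j\big).
$$
Given $(s,t)$, these signs are independent and have means $y_j(s)/K$ and $z_j(t)$. Let $\calF_j$ be generated by $\calM_{C_j}$ and the $u_i,v_i$ with $i<j$. Both $\xi_j$ and $\eta_j$ are $\calF_{j+1}$-measurable, and by (\ref{md}) both have conditional mean zero given $\calF_j$. Consequently:
\begin{itemize}
\item[(I)] Each of $\xi_j$ and $\eta_j$ is a symmetric sign independent of $\calF_j$. So if for every $j$ we select {\sl one} of $\xi_j$ and $\eta_j$, then the selected signs and $\calF_0$ are independent.
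\end{itemize}
The same reasoning applies when $s$ or $t$ is given the law $m$:
\begin{itemize}
\item[(II)] If $s$ has law $m$, then the $\xi_j$ are independent symmetric signs, independent of $1_G(s)$. If $t$ has law $m$, then the $\eta_j$ are independent symmetric signs.
\end{itemize}

Put $Z_{\a,n}:=N_n^{-1}\sum_{j\in B_{\a,n}}\xi_j\eta_j$. The variables $\xi_j\eta_j-y_j(s)z_j(t)/K$ are orthogonal and have $L_2$ norm at most one. Since $|\delta_j|\le2K$, (\ref{orth}) gives $\|N_n^{-1}\sum_{j\in B_{\a,n}}\delta_j\|_2^2\le5K^2/N_n$. Hence $\|Z_{\a,n}-\rho/K\|_2\le4N_n^{-1/2}$. By (\ref{N}), the error event
$$
E_{\a,n}:=\{q(Z_{\a,n})\ne q(\rho/K)\}
$$
has probability at most $4^{-n}$.

\medskip\noindent{\sl The code words.} By a {\sl cylinder} we mean an event that prescribes the values of finitely many $\xi_j$. We claim that there are $c_{\a,n}\in\{-1,1\}^{B_{\a,n}}$ such that, for every $\a$, every cylinder $V'$ that involves only indices $j<\omega\a$, and both choices of sign,
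\begin{equation}\label{words}
\lim_{n\to\infty}\Prob\big(E_{\a,n}\ \big|\ V'\cap\{\xi_{|B_{\a,n}}=\pm c_{\a,n}\}\big)=0 .
\end{equation}
Fix $\a$. The conditional probabilities of the events $E_{\a,n}$, $n=0,1,\dots$, given all the $\xi_j$ are functions of the $\xi_j$ with $j$ in one countable set $J$. As the $\xi_j$ are independent, the probability in (\ref{words}) does not change when we delete from $V'$ the conditions with $j\notin J$. So only countably many $V'$ have to be considered. Choose the $c_{\a,n}$ uniformly and independently at random. For fixed $V'$ and a fixed sign, the expected value of the $n$-th term in (\ref{words}) is $\Prob(E_{\a,n}\mid V')\le4^{-n}/\Prob(V')$. This is summable, so (\ref{words}) holds for almost every choice. The claim is proved.

\medskip\noindent{\sl The decoder.} Put
$$
Y_{\a,n}:=q\Big(N_n^{-1}\sum_{j\in B_{\a,n}}c_{\a,n}(j)\,\eta_j\Big).
$$
Then $Y_{\a,0}\ne0$, and $Y_{\a,n}\ne0$ with probability at most $4^{-n}$ by (\ref{N}). So almost surely the sequence $(Y_{\a,n})_n$ has a last nonzero term, which we call $\zeta_\a$. It is an odd function of the $\eta_j$ with $\omega\a\le j<\omega\a+\omega$. By (II), when $t$ has law $m$ the point $\zeta=(\zeta_\a)_{\a<\la}$ is uniformly distributed on $D_\la$. Therefore
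$$
(\Psi f)(t):=\E_v f(\zeta)
$$
defines a weak$^*$ continuous contraction $\Psi:L_\infty(D_\la)\to L_\infty(m)$; here $\E_v$ is integration over the variables $v_j$. We shall prove that
\begin{equation}\label{goal}
\|U^*\Psi f\|_\infty\ge\frac a5\,\|f\|_\infty\qquad\text{for every odd }f\in L_\infty(D_\la).
\end{equation}
Odd extension from the half cube on which the first coordinate is $1$ is a weak$^*$ continuous isometry of a copy of $L_\infty(D_\la)$ onto the odd functions. Its composition with $\Psi$ is then the adjoint of the required operator $\Phi$.

\medskip\noindent{\sl Sending a message.} Let $f$ be odd with $|f|\le1$. Let $F\subset\la$ be finite, let $\sigma\in\{-1,1\}^F$, and let $f_\sigma$ be the average of $f$ over the points of $D_\la$ that extend $\sigma$. Fix $\e>0$. We choose integers $n_\a\ge1$, $\a\in F$, and set
$$
V:=\bigcap_{\a\in F}\{\xi_{|B_{\a,n_\a}}=\sigma_\a c_{\a,n_\a}\}.
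$$
The event $E_{\a,n_\a}$ belongs to $\calF_j$ for every $j$ beyond $B_{\a,n_\a}$. By (I), the conditions in $V$ that come from ordinals larger than $\a$ do not affect $\Prob(E_{\a,n_\a}\mid V)$. So by (\ref{words}) we can choose the $n_\a$, in increasing order of $\a$, so that
$$
\Prob(E_{\a,n_\a}\mid V)<\e\qquad\text{and}\qquad4^{-n_\a}<\e\qquad\text{for all }\a\in F.
$$
By (I) again, given $V$, the probability that $Y_{\a,n}\ne0$ for some $n>n_\a$ is less than $\e$.

For $\a\in F$ let $\zeta'_\a$ be the last nonzero $Y_{\a,n}$ with $n<n_\a$, and for $\a\notin F$ let $\zeta'_\a=\zeta_\a$. The point $\zeta'$ is a function of the $\eta_j$ with $j$ outside the blocks used in $V$. By (I), $\zeta'$ is uniformly distributed, and $\zeta'$, $V$ and $\calF_0$ are independent. Let $\zeta''$ be obtained from $\zeta'$ by replacing its coordinates in $F$ by $\sigma$ if $\rho>r$, replacing them by $-\sigma$ if $\rho<-r$, and leaving them alone otherwise. Since $f$ is odd, $f_{-\sigma}=-f_\sigma$ and $f$ has mean zero. Hence
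$$
\E[\varphi\,1_G(s)f(\zeta'')\mid V]=b(r)f_\sigma .
$$
On $V$ we have $Y_{\a,n_\a}=\sigma_\a q(Z_{\a,n_\a})$ for $\a\in F$, and outside $E_{\a,n_\a}$ this equals $\sigma_\a q(\rho/K)$. It follows that $\Prob(\zeta\ne\zeta''\mid V)\le2|F|\e$, and so
\begin{equation}\label{close}
\big|\,\E[\varphi\,1_G(s)f(\zeta)\mid V]-b(r)f_\sigma\big|\le4|F|\e .
\end{equation}

Finally, $V$ is determined by $s$ and the $u_j$, so we may put $g(s):=1_G(s)\,\E_u(1_V)/\Prob(V)$. This function is bounded and nonnegative, and $\|g\|_1=m(G)$ by (II). By (\ref{rep}) and the independence of the $u_j$, the $v_j$ and $(s,t)$,
$$
\int(Ug)\,\Psi f\,dm=\E[\varphi\,1_G(s)f(\zeta)\mid V].
$$
As $\e$ was arbitrary, (\ref{close}) and (\ref{r}) give $\|U^*\Psi f\|_\infty\ge b(r)|f_\sigma|/m(G)\ge(a/5)|f_\sigma|$. The supremum of $|f_\sigma|$ over all $F$ and $\sigma$ is $\|f\|_\infty$. This proves (\ref{goal}). \qed

\noindent{\bf Remark.} Theorem \ref{code} already gives a special case of the main result. Let $X$ be complemented in $L_1(D_\la)$ and have density character $\la$, where $\cf\la>\aleph_0$. By Lemma \ref{ess}(a), Theorem \ref{code} applies to the projection, so $L_1(D_\la)$ is a quotient of $X$. Thus $X^*$ and $L_\infty(D_\la)$ embed into each other, and they are isomorphic by Proposition \ref{decomp}.

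\medskip

For cardinals of countable cofinality we shall need to know that a large part of $U$ can be seen on a small set.

\begin{co}\label{small}
Under the hypotheses of Theorem \ref{code}, let $0\le h\in L_1(\nu)$ and $\delta>0$. Then there is a set $A$ with $\int_Ah\,d\nu<\delta$ and $\|1_AU\|_\la>a/10$.
\end{co}

\pf Take $\Phi$ from Theorem \ref{code}, and partition $D_\la$ into $N$ sets of positive measure. The functions $|\Phi|^*1_Q$, for $Q$ in the partition, are nonnegative and have sum at most one. So one of them, $\psi=|\Phi|^*1_Q$, satisfies $\int\psi h\,d\nu\le\|h\|_1/N$. Let $A:=\{\psi>a/(20\|U\|)\}$. If $N$ is large, then $\int_Ah\,d\nu<\delta$. Moreover $\|1_Q\Phi1_{A^c}U\|\le a/20$, while $\|1_Q\Phi U\|_\la\ge a/5$ by Lemma \ref{ess}(a). Hence $\|1_AU\|_\la\ge\|1_Q\Phi1_AU\|_\la\ge3a/20$. \qed

\section{Arbitrary measures and cardinals}

We now combine many applications of Theorem \ref{code}. To keep them from interfering with each other we use Rosenthal's lemma \cite{ros2}, which is the case of a single set $\Delta_j$ in the next statement. The proof is an adaptation of Kupka's \cite{kup}.

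\begin{lm}\label{rosenthal}
Let $\tau$ be an infinite cardinal. Let $(\Delta_j)_{j\in J}$, where $1\le|J|\le\tau$, be subsets of a set $\Delta$ that are linearly ordered by inclusion and have cardinality $\tau$. Call a subset of $\Delta$ {\sl large} if it has $\tau$ points in every $\Delta_j$. Let $(\nu_\b)_{\b\in\Delta}$ be uniformly bounded, nonnegative, finitely additive measures on the power set of $\Delta$, and let $\e>0$. Then there is a large set $\Delta'$ such that $\nu_\b(\Delta'\setminus\{\b\})<\e$ for all $\b\in\Delta'$.
\end{lm}

\pf Suppose not, and let $H$ be large. By a recursion of length $\tau$ we can find disjoint large subsets $H_\a$ of $H$, $\a<\tau$. Call $\b\in H_\a$ bad if $\nu_\b(H_\a\setminus\{\b\})\ge\e$. By assumption, the points of $H_\a$ that are not bad do not form a large set. Since the $\Delta_j$ form a chain, $H_\a$ has a bad point in every $\Delta_j$. Take a map $j:\tau\to J$ that assumes each value $\tau$ times, and pick a bad point in $H_\a\cap\Delta_{j(\a)}$ for each $\a$. These points form a large set $H'\subset H$, and $\nu_\b(H\setminus H')\ge\e$ for all $\b\in H'$. Starting from $\Delta$ and repeating this $k$ times, we find $\b$ with $\nu_\b(\Delta)\ge k\e$. For large $k$ this is impossible. \qed

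A subspace $X$ of $L$ is {\sl locally complemented} if there is an operator $P:L\to L^{**}$ which has range in $X^{\perp\perp}$ and is the identity on $X$. Until the end of the proof of Theorem \ref{lattice}, $X$ is an infinite dimensional, locally complemented subspace of an $L_1$ space $L$, and $X$ generates $L$ as a Banach lattice. Identify $X^{\perp\perp}$ with $X^{**}$. Then $x^*\mapsto\langle P(\cdot),x^*\rangle$ is a right inverse for the restriction map $L^*\to X^*$. So $X^*$ is isomorphic to a complemented subspace of $L^*$, and in particular it is injective. Also
\begin{equation}\label{restrict}
|\langle Pg,\phi\rangle|\le\|P\|\,\|g\|\,\|\phi_{|X}\|\qquad\text{for }g\in L,\ \phi\in L^*.
\end{equation}

Write $L=L_1(\Omega,\mu)$, where $\Omega$ is the disjoint union of spaces $\Omega_i=D_{\kappa_i}$, $i\in I$, and put $\theta:=|I|+\aleph_0$. For $B\subset I$ let $\Omega_B:=\bigcup_{i\in B}\Omega_i$. Unions of measurable sets are taken in the measure algebra, which is complete. The space $1_{\Omega_i}X$ generates $L_1(\Omega_i)$. So it is nonzero, and its density character is $\kappa_i$ when $\kappa_i$ is uncountable.

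The bidual $L^{**}$ is an $L_1$ space of finitely additive measures on $\Omega$, and $L$ is a band in it. Thus $P=T+S$, where $T$ takes values in $L$ and $S$ takes values in the complementary band. The moduli $|T|$ and $|S|$ take values in the same two bands, and $T$ is the identity on $X$. If $W$ is one of $P,T,S$ and $A\subset\Omega$, define $\psi_{W,A}\in L_\infty(\mu)$ by $\int g\,\psi_{W,A}\,d\mu=\langle|W|g,1_A\rangle$. Then
\begin{equation}\label{psi}
|\langle Wg,\phi\rangle|\le\|\phi\|_\infty\int|g|\,\psi_{W,A}\,d\mu\qquad\text{whenever $\phi$ is supported in $A$.}
\end{equation}

Call $B\subset I$ {\sl invariant} if $T$ maps $L_1(\Omega_B)$ into itself. All the functions in $TL_1(\Omega_i)$ vanish outside the support of $|T|1_{\Omega_i}$, which meets only countably many $\Omega_{i'}$. Hence every $B$ lies in an invariant set of cardinality at most $|B|+\aleph_0$. If $B$ is invariant, then
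\begin{equation}\label{fixed}
T_B:=1_{\Omega\setminus\Omega_B}\,T\,1_{\Omega\setminus\Omega_B}\quad\text{is the identity on}\quad 1_{\Omega\setminus\Omega_B}X .
\end{equation}

Let $\cf\la>\aleph_0$. A {\sl $\la$-cell of strength $a$} is a pair $(G,A)$ of subsets of $\Omega$ such that $0<\mu(G)<\infty$, $A$ is $\sigma$-finite, and $\|1_AT1_{G'}\|_\la>a$ for every $G'\subset G$ of positive measure. Cells play the part that the large disjoint pieces play in \cite{js}.

\begin{lm}\label{find}
Let $\la>\theta$ have uncountable cofinality, and suppose that for some $\la'<\la$ the set $\{i:\kappa_i>\la'\}$ has cardinality less than $\cf\la$. (This is automatic if $\la$ is regular.) Let $B$ be invariant, and suppose that $\kappa_i\ge\la$ for some $i\notin B$. Then there is a $\la$-cell $(G,\Omega_{B'})$ of strength $1/2$ with $B'$ countable and disjoint from $B$.
\end{lm}

\pf By (\ref{fixed}) and Lemma \ref{ess}(a), $\|T_B\|_\la\ge1$. The sum of the spaces $L_1(\Omega_i)$ with $\kappa_i\le\la'$ has density character less than $\la$. So Lemma \ref{ess}(b) gives an $i\notin B$ with $\|T_B1_{\Omega_i}\|_\la>1/2$. We have $T_B1_{\Omega_i}=1_{\Omega_{B'}}T1_{\Omega_i}$ for a countable $B'$ disjoint from $B$. Now apply Lemma \ref{ess}(c). \qed

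Given cells $(G_\b,A_\b)_{\b\in\Delta}$ with the $A_\b$ disjoint, put
\begin{equation}\label{nu}
\nu_\b(H):=\mu(G_\b)^{-1}\big\langle|P|1_{G_\b},\,1_{\bigcup_{\gamma\in H}A_\gamma}\big\rangle,\qquad H\subset\Delta .
\end{equation}
These are nonnegative finitely additive measures bounded by $\|P\|$.

\begin{lm}\label{glue}
For $\b\in\Delta$ let $(G_\b,A_\b)$ be a $\la_\b$-cell of strength $a>0$. Suppose that the $A_\b$ are disjoint and that $\nu_\b(\Delta\setminus\{\b\})<a/100$ for all $\b$. Then $\big(\sum_{\b\in\Delta}L_1(D_{\la_\b})\big)_1$ is a quotient of $X$.
\end{lm}

\pf Let $\e=a/100$ and fix $\b$. The finitely additive measures $|S|1_{G_\b}$ and $|T|1_{G_\b}$ are disjoint. So there is $A'_\b\subset A_\b$ with
$$
\langle|S|1_{G_\b},1_{A'_\b}\rangle+\langle|T|1_{G_\b},1_{A_\b\setminus A'_\b}\rangle<\e\,\mu(G_\b).
$$
Let $O_\b$ be the union of the $A_\gamma$ with $\gamma\ne\b$. The nonnegative function
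$$
\psi_{P,O_\b}+\psi_{S,A'_\b}+\psi_{T,A_\b\setminus A'_\b}
$$
has average less than $2\e$ over $G_\b$. Hence it is less than $2\e$ on a set $G'_\b\subset G_\b$ of positive measure. By (\ref{psi}), $\|1_{A'_\b}T1_{G'_\b}\|_{\la_\b}>a-2\e$. Theorem \ref{code} gives a contraction $\Phi_\b:L_1(A'_\b)\to L_1(D_{\la_\b})$ such that $\Phi_\b1_{A'_\b}T$, restricted to $L_1(G'_\b)$, is $(a-2\e)/5$-onto.

As the $A'_\b$ are disjoint, $\Phi:=(\Phi_\b1_{A'_\b})_{\b\in\Delta}$ is a contraction from $L$ into the $\ell_1$ sum. Let $f=(f_\b)$ be a unit vector in the dual of this sum, and let $g$ be in the unit ball of $L_1(G'_\b)$. Then
$$
\langle Pg,\Phi^*f\rangle=\langle Tg,\Phi_\b^*f_\b\rangle+\langle Sg,\Phi_\b^*f_\b\rangle+\langle Pg,1_{O_\b}\Phi^*f\rangle .
$$
By (\ref{psi}), the sum of the last two terms has modulus at most $2\e$. Take the supremum over $g$ and $\b$ and use (\ref{restrict}) to get
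$$
\|P\|\,\|(\Phi^*f)_{|X}\|\ge\frac{a-2\e}5-2\e>\frac a6 .
$$
Thus $\Phi_{|X}$ is surjective. \qed

\begin{thm}\label{lattice}
Let $X$ be an infinite dimensional, locally complemented subspace of an $L_1$ space $L$, and suppose that $X$ generates $L$ as a Banach lattice. Then $X^*$ is isomorphic to $L^*$. Both are isomorphic to a space
\begin{equation}\label{Y}
Y=\ell_\infty(\theta)\oplus\ell_\infty\big(\tau_1;L_\infty(D_{\la_1})\big)\oplus\dots\oplus\ell_\infty\big(\tau_N;L_\infty(D_{\la_N})\big),
\end{equation}
where $0\le N<\infty$ and $\aleph_0\le\tau_N<\dots<\tau_1\le\theta<\la_1<\dots<\la_N$.
\end{thm}

\pf Let $\kappa:=\sup_i\kappa_i$. If $\kappa\le\theta$, put $N=0$. Otherwise define, for cardinals $\gamma$ with $\theta\le\gamma<\kappa$,
$$
n(\gamma):=\aleph_0+|\{i:\kappa_i>\gamma\}| .
$$
This function is non increasing and cardinal valued, so it takes only finitely many values $\tau_1>\dots>\tau_N$. Let $\theta=\la_0<\la_1<\dots<\la_N=\kappa$ be such that $n=\tau_k$ on $[\la_{k-1},\la_k)$. This defines $Y$.

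The sum of the spaces $L_1(\Omega_i)$ with $\kappa_i\le\theta$ has density character at most $\theta$, so its dual embeds into $\ell_\infty(\theta)$. There are at most $\tau_k$ indices $i$ with $\la_{k-1}<\kappa_i\le\la_k$. Therefore $L^*$, and hence also $X^*$, embeds into $Y$. We shall show that each summand of $Y$ embeds into $X^*$, and hence into $L^*$. Proposition \ref{decomp} then finishes the proof.

\medskip\noindent{\sl The summand $\ell_\infty(\theta)$.} If $I$ is countable, we use the fact that every infinite dimensional injective space contains $\ell_\infty$ \cite{ros2}. Let $I$ be uncountable. If $B$ is invariant and $|B|<\theta$, then $\|T_B\|\ge1$ by (\ref{fixed}). So there are a unit vector $g\in L$ and a countable set $B'$ disjoint from $B$ with $\|1_{\Omega_{B'}}Tg\|>1/2$. Since $Tg$ and $Sg$ are disjoint, $\langle Pg,\phi\rangle>1/2$ for some norm one $\phi\in L^*$ supported in $\Omega_{B'}$.

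Repeat this $\theta$ times, at each step taking for $B$ an invariant set of cardinality less than $\theta$ that contains the earlier sets $B'$. We obtain unit vectors $g_\b\in L$ and norm one functions $\phi_\b$, supported in disjoint sets $A_\b$, with $\langle Pg_\b,\phi_\b\rangle>1/2$ for $\b<\theta$. Apply Lemma \ref{rosenthal} with $\e=1/4$ to the measures $H\mapsto\langle|Pg_\b|,1_{\bigcup_{\gamma\in H}A_\gamma}\rangle$, and let $\Delta'$ be the resulting set of cardinality $\theta$. By (\ref{restrict}), for $(t_\b)\in\ell_\infty(\Delta')$,
$$
\|P\|\,\Big\|\Big(\sum_{\b\in\Delta'}t_\b\phi_\b\Big)_{|X}\Big\|\ge\frac14\sup_\b|t_\b| .
$$
So $x\mapsto(\langle x,\phi_\b\rangle)_{\b\in\Delta'}$ maps $X$ onto a copy of $\ell_1(\theta)$.

\medskip\noindent{\sl The other summands.} Fix $k\ge1$ and write $\tau=\tau_k$, $\la=\la_k$, $\la'=\la_{k-1}$. Thus $\tau\le\theta\le\la'<\la$. For every cardinal $\gamma\in[\la',\la)$ the set $\{i:\kappa_i>\gamma\}$ is nonempty and has cardinality at most $\tau$, with equality if $\tau$ is uncountable. We prove that
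\begin{equation}\label{quot}
\ell_1\big(\tau;L_1(D_\la)\big)\ \text{ is a quotient of }X .
\end{equation}

Suppose first that $\cf\la>\tau$. Then the cardinals $\kappa_i$ that lie in $(\la',\la)$ are bounded below $\la$. So the set $\{i:\kappa_i\ge\la\}$ is nonempty, and it has cardinality $\tau$ if $\tau$ is uncountable. If $\tau=\aleph_0$, Lemma \ref{find} with $B=\emptyset$ gives one $\la$-cell. By Lemma \ref{glue}, $L_1(D_\la)$ is a quotient of $X$, and this space is isometric to $\ell_1(\aleph_0;L_1(D_\la))$. If $\tau$ is uncountable, apply Lemma \ref{find} $\tau$ times, at each step taking for $B$ an invariant set of cardinality less than $\tau$ that contains the earlier sets $B'$. This gives $\la$-cells $(G_\b,A_\b)$, $\b<\tau$, of strength $1/2$ with disjoint $A_\b$. By Lemma \ref{rosenthal}, applied to the measures (\ref{nu}), some $\tau$ of these cells satisfy the hypothesis of Lemma \ref{glue}. Again (\ref{quot}) follows.

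Suppose now that $\cf\la\le\tau$. Then $\la$ is singular, and we can take an increasing sequence $(\gamma_j)_{j<\cf\la}$ of successor cardinals in $(\la',\la)$ with supremum $\la$. We claim that there are cardinals $\la_\b$ taken from this sequence, and $\la_\b$-cells $(G_\b,A_\b)$ of strength $1/25$, $\b<\tau$, such that the $A_\b$ are disjoint and each set $\Delta_j:=\{\b:\la_\b\ge\gamma_j\}$ has cardinality $\tau$.

If $\tau$ is uncountable, let $\b\mapsto\la_\b$ assume each value $\gamma_j$ exactly $\tau$ times. Each set $\{i:\kappa_i\ge\gamma_j\}$ has cardinality $\tau$, so the recursion just used produces the cells.

If $\tau=\aleph_0$, then $\cf\la=\aleph_0$, and we construct a $\gamma_n$-cell for each $n<\omega$. Suppose $\tilde G_l$ has been chosen for $l<n$. Lemma \ref{find} with $B=\emptyset$ gives a $\gamma_n$-cell $(G,A)$ of strength $1/2$. Apply Corollary \ref{small} to $1_AT1_G$, and then apply Lemma \ref{ess}(c). This gives a $\gamma_n$-cell $(\tilde G_n,\tilde A_n)$ of strength $1/20$ such that
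$$
\int_{\tilde A_n}|T|1_{\tilde G_l}\,d\mu<\frac{2^{-n}}{100}\,\mu(\tilde G_l)\qquad\text{for all }l<n .
$$
When all these cells have been chosen, let $R_n:=\bigcup_{l>n}\tilde A_l$ and $A_n:=\tilde A_n\setminus R_n$. The sets $A_n$ are disjoint. The function $\psi_{T,R_n}$ has average less than $1/100$ over $\tilde G_n$, so it is less than $1/100$ on a set $G_n\subset\tilde G_n$ of positive measure. By (\ref{psi}), $(G_n,A_n)$ is a $\gamma_n$-cell of strength $1/20-1/100=1/25$. The claim is proved.

By Lemmas \ref{rosenthal} and \ref{glue}, there is a set $\Delta'$ with $\tau$ points in every $\Delta_j$ such that $\big(\sum_{\b\in\Delta'}L_1(D_{\la_\b})\big)_1$ is a quotient of $X$. Choose distinct points $\b(\a,j)\in\Delta'\cap\Delta_j$ for $\a<\tau$ and $j<\cf\la$. Using conditional expectations, we see that $\ell_1\big(\tau;(\sum_jL_1(D_{\gamma_j}))_1\big)$ is a quotient of $X$. Finally, regard each $L_1(D_{\gamma_j})$ as a subspace of $L_1(D_\la)$. The summation map from $(\sum_jL_1(D_{\gamma_j}))_1$ to $L_1(D_\la)$ is $1$-onto, because the image of the unit ball contains every function of norm at most one that depends on finitely many coordinates. This proves (\ref{quot}). \qed

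The result announced in the Introduction now follows.

\begin{thm}\label{main}
Let $Z$ be an injective Banach space that is isomorphic to a dual space. Then $Z$ is isomorphic to $L_\infty(\mu)$ for some measure $\mu$, and hence to a $1$-injective space. If $Z$ is infinite dimensional, then it is isomorphic to a space of the form (\ref{Y}), and in particular to $\ell_\infty(Z)$.
\end{thm}

\pf We may assume that $Z=X^*$ is infinite dimensional. Since $X^*$ is injective, there are operators $A:X^*\to\ell_\infty(\Gamma)$ and $B:\ell_\infty(\Gamma)\to X^*$ such that $BA$ is the identity. Then $J:=(B^*)_{|X}$ is an isomorphism of $X$ into the $L_1$ space $\ell_\infty(\Gamma)^*$, and $A^*J$ is the canonical embedding of $X$ into $X^{**}$. Let $L$ be the closed sublattice generated by $JX$. It is an $L_1$ space. Regarding $J$ as a map into $L$, put $P:=J^{**}(A^*)_{|L}$. This operator has range in $(JX)^{\perp\perp}$ and is the identity on $JX$. So Theorem \ref{lattice} applies to $JX$. \qed

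When the space is small in the sense of \cite{ros1} or \cite{js}, a single cardinal determines the dual.

\begin{co}\label{ccc}
Let $X$ be an infinite dimensional ${\cal L}_1$ space of density character $\kappa$. Suppose that $\ell_1(\aleph_1)$ does not embed into $X$, or that $\ell_\infty(\aleph_1)$ does not embed into $X^*$. Then $X^*$ is isomorphic to $L_\infty(D_\kappa)$. If $\kappa$ is uncountable, then $L_1(D_\kappa)$ is a quotient of $X$.
\end{co}

\pf Take $L$ as in the proof of Theorem \ref{main}; it has density character $\kappa$. If $I$ were uncountable, the proof of Theorem \ref{lattice} would give a surjection of $X$ onto $\ell_1(\aleph_1)$. Then $\ell_1(\aleph_1)$ would embed into $X$ and $\ell_\infty(\aleph_1)$ would embed into $X^*$. So $\theta=\aleph_0$. If $\kappa=\aleph_0$, then $N=0$ and $Y=\ell_\infty$, which is isomorphic to $L_\infty(D_{\aleph_0})$ by Proposition \ref{decomp}. Otherwise $N=1$, $\tau_1=\aleph_0$ and $\la_1=\kappa$. Then $Y$ is isomorphic to $L_\infty(D_\kappa)$, and the last assertion follows from (\ref{quot}). \qed

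\end{document}
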